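\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Random walk on the interchange process]{Law of large numbers for the random walk on the interchange process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a random walk on $\Z^d$ whose transition probabilities are carried by the particles of an interchange process of rate $\gamma$ and are initially i.i.d.\ with law $\mu$. We prove that $X_t/t$ converges almost surely to a deterministic velocity for every $d\ge1$, every $\gamma>0$ and every $\mu$. No assumption of drift or ellipticity is needed. The velocity lies within $C\gamma^{-d/4}$ of the annealed drift. The result covers the walk on the one-dimensional exclusion process at its critical density.
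\end{abstract}

\maketitle

\section{Introduction, model and result}

Place one particle on each site of $\Z^d$ and mark it with a probability vector on the $2d$ directions, the marks being i.i.d. Neighboring particles swap at rate $\gamma$. At each integer time a walker reads the mark of the particle at its position and uses it to choose a step. The environment is conservative and mixes slowly, and the walker may meet the same particle many times. We ask whether the walker has an asymptotic velocity.

Salvi and Simenhaus \cite{SS18} introduced the model in this generality. Assuming a non-zero annealed drift, they showed that for large $\gamma$ the ratio $X_t/t$ is eventually close to that drift. They left its convergence open. More is known for $d=1$ and two possible marks, which is the walk on the symmetric exclusion process. There the law of large numbers was proved under a strong drift condition in \cite{AdSV13}, and in regimes of large or small $\gamma$ in \cite{HS15}. Hil\'ario, Kious and Teixeira \cite{HKT20} obtained it for all but at most two densities. Conchon-Kerjan, Kious and Rodriguez \cite{CKR24} reduced the exceptions to one critical density, and listed the law of large numbers there as an open question; see also \cite{CP26}. These non-perturbative results rely on monotonicity in the density. In higher dimension, the closest results we know concern a Poisson cloud of independent particles, at high density under a drift condition \cite{BHSST19}, or at any density when $d\ge5$ \cite{BV24}. For recent work on the corresponding question in static i.i.d.\ environments, which we do not use, see \cite{HoS26,OAI26}.

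We prove the law of large numbers for all values of the parameters. This improves the theorem of \cite{SS18} in three respects:
\begin{itemize}
\item[(i)] $X_t/t$ converges, and its limit is deterministic;
\item[(ii)] the rate $\gamma$ is arbitrary and the annealed drift may vanish;
\item[(iii)] the distance between the velocity and the annealed drift is bounded explicitly in $\gamma$.
\end{itemize}

Several ingredients have earlier sources. The multiscale dissolution of traps comes from \cite{HS15,SS18}. Record times are used as in \cite{SZ99}, and the ordering of one-dimensional paths as in \cite{HKT20}. Deducing local exchangeability from entropy production is the method of \cite{GPV88}. Our sampling lemma is in the spirit of the concentration bounds for decision trees in \cite{BIL12}. The idea that a coupling of infinite mean duration suffices for uniqueness appears in the theory of $g$-measures \cite{JOP12}.

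\subsection{Notation, model and main result}
Let $\cN=\{\pm e_1,\dots,\pm e_d\}$ and let $\cS$ be the simplex of probability vectors on $\cN$. The drift of $s\in\cS$ is $D(s)=\sum_{e\in\cN}s(e)e$. We write $|\cdot|$ for the sup norm and $\Lambda_L=[-L,L]^d\cap\Z^d$. For $\eta\in\cS^{\Z^d}$, $x\in\Z^d$ and a permutation $\sigma$ of $\Z^d$, we set $\theta_x\eta=\eta(x+\cdot)$ and $\sigma\eta=\eta\circ\sigma^{-1}$. A permutation is \emph{finitary} if it moves finitely many sites.

Each edge carries an independent Poisson clock of rate $\gamma$, whose rings exchange the particles at its endpoints. We write $\P$ for the law of the clocks, $\sigma_t(x)$ for the position at time $t$ of the particle started at $x$, and $\eta_t=\sigma_t\eta_0$. The walker starts at $X_0=0$. At each integer time $t$ it \emph{reads} the particle at $X_t$, and steps to $X_t+e$ with probability $\eta_t(X_t)(e)$, using an independent uniform variable $U_t$.

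The joint law of environment and walker is $P^\lambda$ when $\eta_0$ has law $\lambda$, and $P^\eta$ when $\eta_0=\eta$. Given a probability measure $\mu$ on $\cS$, we put $\pi=\mu^{\otimes\Z^d}$ and $P=P^\pi$, with expectation $E$. Under $P$ the environment is stationary, and we extend it to negative times when convenient.

\begin{theorem}\label{thm}
For every $d\ge1$, every $\gamma>0$ and every probability measure $\mu$ on $\cS$, there is a deterministic $v\in\R^d$ such that
\[
\lim_{t\to\infty}\frac{X_t}{t}=v\qquad P\text{-a.s.}
\]
Moreover $|v-\E_\mu[D]|\le C_d\,\gamma^{-d/4}$, where $C_d$ depends only on $d$.
\end{theorem}

Taking $d=1$ and $\mu$ supported on two points answers the existence part of the question in \cite[Section 1.2]{CKR24}. We do not determine the velocity at the critical density, we do not study fluctuations, and we do not claim that the exponent $d/4$ is optimal.

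\subsection{Outline of the paper}
Section \ref{sec:aux} contains the tools. Its main results are Proposition \ref{prop:tame}, which says that the walker rarely sees very unlikely configurations, and Lemma \ref{lem:sample}, which says that a sparse adaptive sample cannot detect a perturbation of small entropy. Theorem \ref{thm} is proved in Section \ref{sec:proof}. Two elementary proofs are in the Appendix.

\section{Auxiliary results on the environment dynamics}\label{sec:aux}

Positive constants $c,C$ may change from line to line and may depend on the parameters that have been fixed. We use four standard facts.

First, each particle performs a simple random walk, forward or backward in time. Its kernel $p_t$ satisfies $p_t(x,y)\le C_d(\gamma t)^{-d/2}$, and for $t\ge1$
\begin{equation}\label{eq:disp}
\P\Big(\sup_{s\le t}|\sigma_s(0)|\ge x\Big)\le Ce^{-c\min(x,\,x^2/t)}.
\end{equation}
Second, Liggett's inequality \cite[Proposition VIII.1.7]{L85} gives, for $A$ finite and any $Y\subset\Z^d$,
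\begin{equation}\label{eq:lig}
\P(\sigma_t(A)\subset Y)\le\prod_{x\in A}\P(\sigma_t(x)\in Y).
\end{equation}
By a union bound, for every integer $m$,
\begin{equation}\label{eq:overlap}
\P(|\sigma_t(A)\cap Y|\ge m)\le\binom{|A|}{m}\big(C_d|Y|(\gamma t)^{-d/2}\big)^m.
\end{equation}
The same bounds hold for $\sigma_t^{-1}$, which has the law of $\sigma_t$.

Third, the rate-one interchange process on a cube of side $\ell$ has spectral gap at least $c\ell^{-2}$, since its gap equals that of a single particle \cite{CLR10}.

Fourth, let $(\cG_t)$ be a filtration and let $A_t\in\cG_{t+T}$ be events of conditional probability at most $p$ given $\cG_t$. The Azuma--Hoeffding inequality, applied to each residue class modulo $T\le n$, gives
\begin{equation}\label{eq:count}
\operatorname{Prob}\Big(\sum_{t<n}\mathbf 1_{A_t}>np+n^{2/3}\Big)\le Te^{-n^{1/3}/T}.
\end{equation}

The environment seen from the walker, $\zeta_t=\theta_{X_t}\eta_t$, is a Feller chain on the compact space $\cS^{\Z^d}$. Set $r=(2d+3)(d+1)+1$. For $F\subset\Z^d$ and $\xi\in\cS^F$, let $\pi^{F,\xi}$ be the law of the configuration equal to $\xi$ on $F$ and i.i.d.\ with law $\mu$ elsewhere. Define
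\[
\|B\|=\sup\{\pi^{F,\xi}(B):\ |F|\le r,\ \xi\in\cS^F\}.
\]
This quantity does not change when the coordinates of $B$ are permuted.

\begin{definition}
A probability measure $\nu$ on $\cS^{\Z^d}$ is \emph{tame} if it is invariant for $(\zeta_t)$ and if, for all large $L$, every open set $B$ that depends only on $\Lambda_L$ and has $\|B\|\le L^{-r}$ satisfies $\nu(B)\le1/L$.
\end{definition}

\begin{proposition}\label{prop:tame}
Let $d\ge2$. Then $P$-a.s.\ every limit point of $\frac1n\sum_{t<n}\delta_{\zeta_t}$ is tame.
\end{proposition}

We also need three lemmas. The first two are proved in the Appendix.

\begin{lemma}\label{lem:quasi}
For $t>0$ and $\tau$ finitary, the law of $\tau\sigma_t$ is absolutely continuous with respect to that of $\sigma_t$.
\end{lemma}

Fix $w\in(0,1]$. A pair of integers $(s,u)$ is \emph{fast} if the particle read at time $s$ moves farther than $wu/4$ from $X_s$ at some moment of $[s,s+u]$. An integer time $t$ is \emph{$K$-calm} if no pair $(s,u)$ with $0\le s\le t$ and $u\ge\max(K,t-s)$ is fast.

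\begin{lemma}\label{lem:calm}
There are constants $\eps_K\to0$ such that $P$-a.s.\ the times that are not $K$-calm have upper density at most $\eps_K$.
\end{lemma}

For the last lemma, let $I$ be a finite set partitioned into \emph{cells} of $k$ sites. An \emph{algorithm} reads at most $N$ coordinates of a configuration in $\cS^I$, chosen adaptively and with the help of independent randomness, and then accepts or rejects. Let $N_b$ be the number of sites that it reads in the cell $b$.

\begin{lemma}\label{lem:sample}
Let $\pi'=(\mu')^{\otimes I}$ for some probability measure $\mu'$ on $\cS$. Let $\lambda$ be a probability measure on $\cS^I$, invariant under permutations inside each cell, whose relative entropy with respect to $\pi'$ is at most $a$. Suppose that, for every cell $b$, acceptance implies $N_b\le k/2$, and $E_{\pi'}[N_b;\mathrm{accept}]\le\rho k$. Then for every integer $n\ge1$,
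\[
P_\lambda(\mathrm{accept})\ge P_{\pi'}(\mathrm{accept})-\sqrt{\frac a{2n}}-\frac{16n^2\rho N}{k}.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{lem:sample}}
Arrange the marks of each cell in a stack. Under $\lambda$ and under $\pi'$, the unread marks of each cell are exchangeable given those already read. We may therefore answer each request for a new site of $b$ with the next mark of the stack of $b$, without changing the law of the run.

Perform $n$ runs one after the other on the same stacks, with independent internal randomness, each run taking marks not used before. A cell is \emph{crowded} for run $j$ if the earlier runs have used more than $k/4$ of its marks. Stop and reject run $j$ if it asks for more than $k/2$ marks from one cell, or for more than $k/(4n)$ marks from a crowded cell. At most $k/4+k/2+n\cdot k/(4n)=k$ marks are then taken from any cell, so the procedure is well defined.

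Under $\lambda$, run $j$ accepts with probability at most $P_\lambda(\mathrm{accept})$. Indeed, given the earlier runs the unused marks are exchangeable, so we may serve run $j$ from the opposite end of each stack. It is then an ordinary run with an additional rejection rule.

Under $\pi'$, whatever the earlier runs were, run $j$ receives independent marks of law $\mu'$. There are at most $4nN/k$ crowded cells. For each of them, Markov's inequality gives $P_{\pi'}(\mathrm{accept},\,N_b>k/(4n))\le4n\rho$. The conditional probability that run $j$ accepts is thus at least $P_{\pi'}(\mathrm{accept})-16n^2\rho N/k$.

The joint law of the $n$ transcripts under $\lambda$ has relative entropy at most $a$ with respect to their law under $\pi'$. By the chain rule there is a $j$ for which the two conditional laws of run $j$, given the earlier runs, have relative entropy at most $a/n$ in $\lambda$-mean. Pinsker's inequality finishes the proof. \qed

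\subsection{Proof of Proposition \ref{prop:tame}}
The limit points are a.s.\ invariant, by the Feller property and the law of large numbers for martingales with bounded increments.

Let $L$ be large, and let $B$ be an open set depending on $\Lambda_L$ with $\|B\|\le L^{-r}$. Put $T=L^{2d+3}$ and $L'=T^2$. Let $\tilde\sigma$ be the permutation obtained at time $T$ when the clocks outside $\Lambda_{L'}$ are suppressed. By \eqref{eq:disp}, $\tilde\sigma^{-1}=\sigma_T^{-1}$ on $\Lambda_{2T}$ except with probability $e^{-cT}$. Define
\[
B'=\big\{\eta:\ \P(\theta_z\tilde\sigma\eta\in B)>T^{-d-1}\text{ for some }z\in\Lambda_T\big\}.
\]
This set is open and depends only on $\Lambda_{L'}$. We claim that
\begin{equation}\label{eq:next}
\|B'\|\le e^{-L}\le(L')^{-r}.
\end{equation}

Fix $F$, $\xi$ and $z$, and let $\sigma^1,\dots,\sigma^L$ be independent copies of $\tilde\sigma$. The $L$-th moment of $\P(\theta_z\tilde\sigma\eta\in B)$ under $\pi^{F,\xi}$ is the probability that $\theta_z\sigma^i\eta\in B$ for all $i$. For $i=1,\dots,L$ in turn, reveal $\sigma^i$ and the marks on $A_i=(\sigma^i)^{-1}(z+\Lambda_L)$. The set $F\cup A_1\cup\dots\cup A_{i-1}$ has at most $CL^{d+1}$ sites. By \eqref{eq:overlap}, it meets $A_i$ in more than $r$ sites with conditional probability at most
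\[
(CL^{2d+1}/T)^{r+1}+e^{-cT}\le L^{-r}.
\]
When it does not, $\theta_z\sigma^i\eta\in B$ has conditional probability at most $\|B\|$. The moment is therefore at most $(2L^{-r})^L$. Since $T^{-d-1}=L^{1-r}$, Markov's inequality gives $\|B'\|\le|\Lambda_T|(2/L)^L$, which implies \eqref{eq:next}.

Next, a union bound over $X_{t+T}-X_t\in\Lambda_T$ shows that on $\{\zeta_t\notin B'\}$,
\begin{equation}\label{eq:down}
P(\zeta_{t+T}\in B\mid\zeta_0,\dots,\zeta_t)\le|\Lambda_T|(T^{-d-1}+e^{-cT})\le C/T.
\end{equation}

By \eqref{eq:next} we can iterate the construction. Set $B_0=B$, $L_0=L$, $B_{j+1}=B_j'$, $T_j=L_j^{2d+3}$ and $L_{j+1}=T_j^2$. Given a large $n$, let $i$ be the least index with $L_i\ge(\log n)^2$. Then $T_0,\dots,T_i$ are bounded by a power of $\log n$. For $t<n$ we have
\[
P(\zeta_t\in B_{i+1})\le|\Lambda_n|\,\pi(B_{i+1})\le|\Lambda_n|e^{-(\log n)^2}.
\]
Combine this with \eqref{eq:count}, \eqref{eq:down} and the Borel--Cantelli lemma. Almost surely, for all large $n$, the set $B_{i+1}$ is not visited before time $n$, and for every $j\le i$
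\[
\#\{t<n:\zeta_t\in B_j\}\le\#\{t<n:\zeta_t\in B_{j+1}\}+T_j+Cn/T_j+n^{2/3}.
\]
Hence the visits to $B$ have upper density at most $\sum_jC/T_j\le1/L$. As $B$ is open, $\nu(B)\le1/L$ for every limit point $\nu$. This holds a.s.\ simultaneously for all such $B$ that are finite unions of sets from a countable base. The general case follows by taking increasing unions. \qed

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

The starting point is the following proposition, valid in every dimension.

\begin{proposition}\label{prop:seed}
Let $e\in\cN$ and $w>0$, and suppose that $P(\limsup_t X_t\cdot e/t>w)>0$. Then there is a non-zero finite measure $\m$ on paths, absolutely continuous with respect to the law of $X$ under $P$, such that:
\begin{itemize}
\item[(i)] $\m$-a.e., $X_t/t$ converges to a limit $V$ with $V\cdot e\ge w$;
\item[(ii)] $\int\#\{t\ge0:X_t\cdot e=z\}\,d\m\le1$ for every $z\in\Z$.
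\end{itemize}
\end{proposition}

\subsection{Outline of the proof}
If $X_t/t$ does not tend to $0$, Proposition \ref{prop:seed} provides a velocity $v\ne0$ that the walker approximately achieves with positive probability. For $d=1$, the ordering of paths then gives the result.

For $d\ge2$ we show that every tame measure has velocity $v$. Suppose that at a time of order $R$ the walker has read no particle of a half-space ahead of it. The marks there are then typically almost exchangeable in large cells, and have entropy of order $\log R$. By Lemma \ref{lem:sample} the walker cannot tell them from fresh marks. It therefore runs with velocity close to $v$ for $M$ times as long, with a probability bounded below \emph{independently of $M$}. Taking $M$ large and iterating, we find that such runs have infinite mean duration. By a counting argument of Kac type, this is impossible in a stationary regime with another velocity.

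\subsection{Proof of Proposition \ref{prop:seed}}
Call $t$ a \emph{record} if $(X_t-X_s)\cdot e\ge w(t-s)$ for all $0\le s\le t$. The records are the times at which $Y_t=X_t\cdot e-wt$ equals its running maximum. Since $Y$ increases by at most $1$ in each step,
\begin{equation}\label{eq:records}
\#\{\text{records in }[m,n]\}\ge Y_n-\max_{s<m}Y_s.
\end{equation}

We first bound how often a given piece of path can follow a record. Fix integers $K,T$ and a set $\cC$ of paths of length $T$. Let $A_t$ be the event that
\begin{itemize}
\item $(X_{t+u}-X_t)_{u\le T}\in\cC$;
\item no particle read at a time $s\le t-K$ is read during $[t,t+T]$;
\item every particle read during $(t-K,t)$ is in $X_t+\Lambda_{2K}$ at time $t$.
\end{itemize}
Let $\cG_s$ be generated by the clocks, the uniform variables and the marks read, all up to time $s$. Given $\cG_s$, the unread marks are i.i.d.\ with law $\mu$. We claim that
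\begin{equation}\label{eq:fresh}
P(A_t\mid\cG_{t-K})\le C_K\,P\big((X_u)_{u\le T}\in\cC\big),
\end{equation}
where $C_K$ is the number of injections $\iota$ from subsets of $\{1,\dots,K-1\}$ into $\Lambda_{2K}$.

To see this, take i.i.d.\ marks $m_1,\dots,m_{K-1}$ and give $m_j$ to the particle read at time $t-j$ if it has not been read before. For a fixed $\iota$, build a configuration $\eta^\iota$ as follows. Put $m_j$ at $\iota(j)$ for $j$ in the domain of $\iota$. At any other site $x$, put $\eta_t(X_t+x)$ if that particle has not been read before time $t$, and a new independent mark otherwise. Given $\cG_{t-K}$, the configuration $\eta^\iota$ has law $\pi$. Run a walker in $\eta^\iota$, using the clocks after time $t$ shifted by $X_t$, and the variables $U_t,U_{t+1},\dots$ On $A_t$, for the $\iota$ that lists the actual positions of the particles first read during $(t-K,t)$, this walker follows $(X_{t+u}-X_t)_{u\le T}$. Summing over $\iota$ proves \eqref{eq:fresh}. By \eqref{eq:count}, a.s.\ the times at which $A_t$ occurs have upper density at most the right side of \eqref{eq:fresh}.

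Fix a realization for which $\limsup_t X_t\cdot e/t>w$, and for which these countably many density bounds and those of Lemma \ref{lem:calm} hold. Let $\chi_t$ be the indicator that $t$ is a record. By \eqref{eq:records} and compactness, the empirical measures of the shifts of $(X_{t+1}-X_t,\chi_t)_t$ have a limit point $Q$ with $Q(\chi_0=1)>0$. It is a stationary law on two-sided sequences, which we view as paths with $X_0=0$. Define
\[
\m=Q\big((X_t)_{t\ge0}\in\cdot\,,\ \chi_0=1\big).
\]

On $\{\chi_0=1\}$ we have $-X_{-s}\cdot e\ge ws$ for all $s\ge0$. By Birkhoff's theorem the forward and backward velocities exist and agree $Q$-a.s., which gives (i). By stationarity, the integral in (ii) is the $Q$-mean of $\#\{t\ge0:\chi_{-t}=1,\ X_{-t}\cdot e=-z\}$. This number is at most $1$, because distinct records lie at distinct levels.

It remains to prove absolute continuity. By (i) and inner regularity, it suffices to show that $\m(\cC)=0$ when $\cC$ is compact, $P$-null, and contained in $\{X_u\cdot e\ge wu/2-J\text{ for all }u\}$ for some $J$. Let $\cC_T$ be the set of restrictions to $[0,T]$ of the paths in $\cC$, and take $K>4J/(3w)$. Suppose that $t$ is a $K$-calm record and that $(X_{t+u}-X_t)_{u\le T}\in\cC_T$. For $s\le t-K$ and $0\le u\le T$,
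\[
(X_{t+u}-X_s)\cdot e\ge w(t-s)+wu/2-J>w(t+u-s)/4,
\]
so the particle read at time $s$ is not read at time $t+u$. Calmness also gives the third condition in $A_t$. Hence $A_t$ occurs, with $\cC_T$ as the set of paths, and therefore
\[
\m(\cC)\le\eps_K+C_K\,P\big((X_u)_{u\le T}\in\cC_T\big).
\]
Let $T\to\infty$, and then $K\to\infty$. \qed

\subsection{Convergence in dimension one}
Start a walker from every even site at time $0$, and drive them all with one field of independent uniform variables indexed by space and time. The walkers always have the same parity and coalesce when they meet, so they stay ordered.

Let $v_+$ be the essential supremum of $\limsup_t X_t/t$, and suppose that $0<w<v_+$. By Proposition \ref{prop:seed}, $P(\liminf_t X_t/t\ge w)>0$. By ergodicity under spatial shifts, a.s.\ some walker started to the left of the origin has this property, and then so does $X$. Thus $X_t/t\to v_+$ a.s.\ if $v_+>0$. The symmetric argument applies if the essential infimum of $\liminf_t X_t/t$ is negative. In the remaining case $X_t/t\to0$ a.s. \qed

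\subsection{Initialization of the renormalization}\label{sec:init}
In the next three subsections $d\ge2$. We may assume that $P(X_t/t\to0)<1$. Then Proposition \ref{prop:seed} applies for some $e\in\cN$. Choose $v$ in the support of the law of $V$ under $\m$, and reset $w=v\cdot e/2>0$. From now on, records and calm times refer to this $w$.

Fix $e'\in\cN$ and a rational number $\beta<v\cdot e'$, and put
\[
S_t=X_t\cdot e'-\beta t.
\]
Let $\eps\le\min(w/10,\,v\cdot e'-\beta)$ be positive, and small enough in terms of $v$, $d$ and $\gamma$ for the proof of Lemma \ref{lem:trial}. For $J$ large, the set of paths
\[
\Gamma=\{|X_t-vt|\le\eps t/2+J\text{ for all }t\}\cap\{d\m/dP\ge1/J\}
\]
has $P(\Gamma)>0$. On $\Gamma$ we have $S_t\ge\eps t/2-J$ and $X_t\cdot e\ge wt-J$. By Proposition \ref{prop:seed}(ii),
\begin{equation}\label{eq:occ}
E[\#\{t:X_t\cdot e=z\};\Gamma]\le J\qquad\text{for all }z\in\Z.
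\end{equation}
Fix $K$ with $\eps_K\le w/16$, and let $H=\{x\in\Z^d:x\cdot e>K\}$.

\begin{definition}
Let $s\ge0$ be real and $t=\lfloor s\rfloor+1$. The time $s$ is \emph{exposed} if $S_t\ge0$ and, at time $s$, no particle read so far lies in $X_t+H$. We let $G_s$ be the event that $s$ is exposed and $\min_{j\le t}S_j\ge-J$.
\end{definition}

For an integer $R$, let $I_R=\bigcup_{R\le t<2R}[t-1,t-\frac12]$, the union being over integers $t$. The quantity that we renormalize is the average
\[
q^\lambda(R)=\frac2R\int_{I_R}P^\lambda(G_s)\,ds .
\]
We write $q^\eta$ when $\lambda=\delta_\eta$.

Fix an integer $M\ge4$, let $R$ be large, and set
\[
N=2MR,\qquad\ell=\lceil R^{9/20}\rceil,\qquad k=\ell^d\ge R^{9/10}.
\]
Choose as \emph{cells} disjoint cubes of side $\ell$, contained in $H\cap\Lambda_{3N}$, that cover $H\cap\Lambda_{2N}$. Let $\Gamma_N$ be the set of paths of length $N$ that have positive $P$-probability and given which $\Gamma$ has conditional probability at least $1/2$. Each such path extends to a path in $\Gamma$, and $P(\Gamma\triangle\Gamma_N)\to0$ by martingale convergence.

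For $h\in[\frac12,1]$, a \emph{trial} starts the environment at time $-h$ and runs the walker for $N$ steps from the origin at time $0$. Let $N_b$ be the number of particles read that were in the cell $b$ at time $-h$. The trial is \emph{successful} if:
\begin{itemize}
\item[(a)] the path belongs to $\Gamma_N$;
\item[(b)] each particle read was in $H$ at time $-h$, and stays within distance $R^{3/5}$ of its position at that time until time $N$;
\item[(c)] $N_b\le k/2$ for every cell $b$;
\item[(d)] for each integer $m\in[N/4,N/2]$, there are at least $wN/8$ integers $j\in[m,m+N/2)$ such that all times in $[j-1,j-\frac12]$ are exposed.
\end{itemize}
A successful trial reads only particles that come from the cells. We can thus view a trial as an algorithm in the sense of Lemma \ref{lem:sample}, which accepts in case of success and rejects as soon as it meets any other particle.

\begin{lemma}\label{lem:trial}
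There is $c_0>0$, not depending on $M$, such that for $R$ large, all $h\in[\frac12,1]$ and all cells $b$,
\[
P(\mathrm{success})\ge c_0/2,\qquad E[N_b;\mathrm{success}]\le CR^{3/5}.
\]
In particular $q^\pi(MR)\ge c_1:=wc_0/8$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the event that every particle ever read stays in $H$ throughout $[-1,-\frac12]$, and set $c_0=P(\Gamma\cap\mathcal H)$. We first show that $c_0>0$.

Let $W$ be the set of positions at time $0$ of the particles ever read. Let $\sigma$ be the permutation produced during $[-\frac12,0]$. Let $A$ be the set of positions at time $-\frac12$ of the particles that stay in $H$ throughout $[-1,-\frac12]$. Then $\mathcal H=\{\sigma^{-1}(W)\subset A\}$. Under $P$ the configuration $\eta_0$ is independent of the earlier clocks, so $(X,W)$, $\sigma$ and $A$ are independent.

By \eqref{eq:disp} and Borel--Cantelli, a.s.\ for all large $t$ every particle that is in $\Lambda_t$ at time $t$ has stayed within $t^{2/3}$ of that position since time $-1$. So on $\Gamma$ the set $\sigma^{-1}(W)$ has finitely many points outside $A$, and finitely many points in the hyperplane $\{x\cdot e=K+1\}$. Since $d\ge2$, the set $A$ a.s.\ has infinitely many points in this hyperplane, by ergodicity. Hence on $\Gamma$ some finitary $\tau$ maps $\sigma^{-1}(W)$ into $A$. There are countably many such permutations, so $P(\Gamma,\ \tau\sigma^{-1}(W)\subset A)>0$ for a deterministic $\tau$. Lemma \ref{lem:quasi}, applied to $\sigma^{-1}$, gives $c_0>0$.

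We now show that on $\Gamma\cap\mathcal H$ each of (a)--(d) fails with probability $o(1)$ as $R\to\infty$, uniformly in $h$. For (a) this was noted above. For (b) it follows from \eqref{eq:disp} and a union bound over $\Lambda_N\times\{0,\dots,N\}$.

For (c), let $\Delta$ be the distance from the origin to $b$. Under (b), particles from $b$ can be read only while the walker is within $R^{3/5}$ of $b$. If $\Delta\le R^{4/5}$, then on $\Gamma$ there are at most $CR^{4/5}<k/2$ such times. If $\Delta>R^{4/5}$, then on $\Gamma$ there are at most $C_v\eps\Delta$ such times, with $C_v$ depending only on $v$, and they all come after $T=\lfloor\Delta/2\rfloor$.

In the second case, run a walker from each $z\in\Lambda_T$ at time $T$, using $U_T,U_{T+1},\dots$ Consider the particles that it reads during its first $C_v\eps\Delta$ visits to the $R^{3/5}$-neighborhood of $b$, and let $W_z$ be the set of their positions at time $T$. This set is determined by $\eta_T$ and by later randomness. It is therefore independent of the permutation $\sigma'$ produced during $[-h,T]$. By \eqref{eq:overlap} and $d\ge2$, if $\eps$ is small enough,
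\[
P\big(|\sigma'(b)\cap W_z|>k/2\big)\le2^k\big(C_dC_v\eps\Delta(\gamma T)^{-d/2}\big)^{k/2}\le2^{-k}.
\]
On $\Gamma$ and under (b) we have $N_b\le|\sigma'(b)\cap W_{X_T}|$. A union bound over $z$ and $b$ settles (c).

For (d), let $j\ge N/4$ be a $K$-calm record. Then $S_j\ge0$ on $\Gamma$. During $[j-1,j]$, the $e$-coordinate of a particle read at a time $i<j$ is at most
\[
X_i\cdot e+w\max(K,j-i)/4\le X_j\cdot e+K.
\]
So all times in $[j-1,j-\frac12]$ are exposed. On $\Gamma$, by \eqref{eq:records}, the interval $[m,m+N/2)$ contains at least $(w/2-3\eps/2)N-2J-1\ge wN/4$ records. By Lemma \ref{lem:calm}, with probability $1-o(1)$ at most $wN/8$ times in $[0,N)$ are not $K$-calm. This settles (d) and proves the first bound.

On success, $N_b$ is at most the time spent by $X\cdot e$ in a fixed interval of length $\ell+2R^{3/5}$ before time $N$. By the definition of $\Gamma_N$ and \eqref{eq:occ}, the time spent at one level has expectation at most $2J$ on $\Gamma_N$. This gives the second bound.

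Finally, by (a) and by (d) with $m=MR$, on success $G_s$ holds for a fraction at least $w/4$ of the times $s\in I_{MR}$. Hence $q^\pi(MR)\ge c_1$.
\end{proof}

\subsection{Renormalization step}

\begin{proposition}\label{prop:renorm}
Fix $M\ge4$. For $R$ large there is an open set $B_R$, depending only on $\Lambda_{R^2}$, such that $\|B_R\|\le R^{-2r}$ and
\[
q^\eta(MR)\ge c_1\,q^\eta(R)-2R^{-1/40}\qquad\text{for all }\eta\notin B_R.
\]
\end{proposition}

\begin{proof}
Throughout the proof we suppress the clocks outside $\Lambda=\Lambda_{R^2}$. By \eqref{eq:disp}, this changes the probability of each event below by at most $e^{-cR}$, whatever the initial configuration. It makes $q^\eta(R)$ and $q^\eta(MR)$ continuous functions of $\eta|_\Lambda$. With this convention, let
\[
B_R=\{\eta:\ q^\eta(MR)<c_1q^\eta(R)-R^{-1/40}\}.
\]
Suppose that $\pi^{F,\xi}(B_R)>R^{-2r}$ for some $F\subset\Lambda$ with $|F|\le r$ and some $\xi$. Let $\lambda$ be the law on $\cS^\Lambda$ obtained by conditioning $\pi^{F,\xi}$ on $B_R$. We will reach a contradiction by proving that
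\begin{equation}\label{eq:goal}
q^\lambda(MR)\ge c_1q^\lambda(R)-o(R^{-1/40}),
\end{equation}
with an error uniform in $F$ and $\xi$. Put
\[
\mu'=(1-\kappa|F|)\mu+\kappa\sum_{x\in F}\delta_{\xi(x)},\qquad\kappa=\frac1{rR|\Lambda|}.
\]
The measures $(\mu')^{\otimes\Lambda}$ and $\mu^{\otimes\Lambda}$ are within $1/R$ in total variation. The density of $\lambda$ with respect to $(\mu')^{\otimes\Lambda}$ is at most $2\kappa^{-r}R^{2r}$, so its relative entropy is at most $a=C\log R$.

\emph{Step 1: entropy production.}
For real $s\ge0$, let $\mathcal F_s$ be generated by $X_0,\dots,X_{\lfloor s\rfloor+1}$, by the marks read up to time $s$, and by the trajectory of each particle read, from its first reading until time $s$. Note that $G_s\in\mathcal F_s$. Let $O_s\subset\Lambda$ be the set of sites occupied by unread particles. Let $f_s$ be the conditional density of $\eta_s|_{O_s}$ given $\mathcal F_s$ under $P^\lambda$, with respect to $(\mu')^{\otimes O_s}$. Integrating against this product measure, define
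\[
a_s=\int f_s\log f_s,\qquad\mathcal E_s=\sum_{\{x,y\}\subset O_s}\int\Big(\sqrt{f_s^{xy}}-\sqrt{f_s}\Big)^2,
\]
where the sum is over edges and $f^{xy}$ is $f$ with the coordinates $x,y$ exchanged.

The jump rates of the particles already read do not depend on the marks, so such a jump only relabels the coordinates of $f_s$. When a new particle is read, the chain rule shows that the mean of $a_s$ does not increase. Between these events, $f_s$ evolves by the interchange dynamics on the edges inside $O_s$. Since $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$, the entropy $a_s$ then decreases at rate at least $2\gamma\mathcal E_s$. Consequently
\begin{equation}\label{eq:prod}
E^\lambda[a_s]\le a,\qquad\int_0^\infty E^\lambda[\mathcal E_s]\,ds\le\frac a{2\gamma}.
\end{equation}

\emph{Step 2: a trial from an exposed time.}
Let $s\in I_R$, $t=\lfloor s\rfloor+1$ and $h=t-s\in[\frac12,1]$. The evolution after time $s$, seen from $(X_t,t)$, is a trial. On $G_s$ its cells lie in $O_s$. Let $\Pi$ be the operator that averages over permutations inside these cells. The spectral gap bound passes to products of cells, so
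\[
\big\|\sqrt{f_s}-\Pi\sqrt{f_s}\big\|_2^2\le C\ell^2\mathcal E_s .
\]
The function $(\Pi\sqrt{f_s})^2$ is fixed by $\Pi$, and by Cauchy--Schwarz it is within $2\|\sqrt{f_s}-\Pi\sqrt{f_s}\|_2$ of $f_s$ in $L^1$. Therefore $\|f_s-\Pi f_s\|_1\le C\ell\sqrt{\mathcal E_s}$.

The marginal of $\Pi f_s$ on the cells is invariant under permutations inside cells, and has relative entropy at most $a_s$. We apply Lemma \ref{lem:sample} to it with $n=\lceil R^{1/15}\rceil$. Replacing $\mu$ by $\mu'$ changes the two bounds of Lemma \ref{lem:trial} by at most $1/R$ and $N/R$. We may thus take $\rho=CR^{3/5}/k$, so that $\rho N/k\le CR^{8/5}/R^{9/5}=CR^{-1/5}$. On $G_s$ we obtain
\[
P^\lambda(\mathrm{success}\mid\mathcal F_s)\ge\frac{c_0}2-C\Big(\ell\sqrt{\mathcal E_s}+\sqrt{a_s}\,R^{-1/30}+R^{-1/15}\Big).
\]
Take expectations on $G_s$ and average over $s\in I_R$. By \eqref{eq:prod} and Jensen's inequality, the error is at most $C\sqrt{\log R}\,(R^{-1/20}+R^{-1/30})$. Hence
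\begin{equation}\label{eq:avg}
\frac2R\int_{I_R}P^\lambda(G_s\cap\mathrm{success})\,ds\ge\frac{c_0}2\,q^\lambda(R)-o(R^{-1/40}).
\end{equation}

\emph{Step 3: concatenation.}
At most $2R$ particles have been read by time $s$. Except with probability $e^{-cR^{1/5}}$, none of them moves farther than $R^{3/5}$ during $[s,2MR]$. Suppose that this holds, that $G_s$ occurs and that the trial succeeds. Since $S_t\ge0$, condition (a) gives $S_j\ge-J$ for all $j\le2MR$.

Apply (d) with $m=MR-t$, which lies in $[N/4,N/2]$. We get at least $wMR/4$ integers $t'\in[MR,2MR)$ for which all times in $[t'-1,t'-\frac12]$ are exposed for the trial. For these, $S_{t'}\ge S_t\ge0$ and $(X_{t'}-X_t)\cdot e\ge wN/4-J>R^{3/5}$. So the particles read before the trial are also outside $X_{t'}+H$ at those times. Thus $G_{s'}$ holds for a fraction at least $w/4$ of the times $s'\in I_{MR}$, and
\[
q^\lambda(MR)\ge\frac w4P^\lambda(G_s\cap\mathrm{success})-e^{-cR^{1/5}}.
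\]
Averaging over $s\in I_R$ and using \eqref{eq:avg} proves \eqref{eq:goal}.
\end{proof}

\subsection{Convergence in dimension $d\ge2$}
Let $\nu$ be tame. Let $Q$ be the law of the two-sided stationary chain $(\zeta_t)_{t\in\Z}$ with marginal $\nu$, together with the walker's path normalized by $X_0=0$. The velocity $V=\lim_{t\to\pm\infty}X_t/t$ exists $Q$-a.s., and its mean is $\int D(\zeta(0))\,d\nu$. We will show that $V=v$ a.s.

This suffices. Indeed, $X_n-\sum_{t<n}D(\zeta_t(0))$ is a martingale with bounded increments. By Proposition \ref{prop:tame}, $P$-a.s.\ every limit point of $X_n/n$ therefore equals $\int D(\zeta(0))\,d\nu$ for some tame $\nu$.

Suppose that $Q(V\ne v)>0$. Choose $e'\in\cN$ and a rational $\beta<v\cdot e'$ with $Q(V\cdot e'<\beta)>0$, and use them in Subsection \ref{sec:init}.

\emph{An upper bound.}
Call $t$ a \emph{ladder time} if $S_t<S_j$ for all $j<t$. On $\{V\cdot e'<\beta\}$ we have $S_j\to\mp\infty$ as $j\to\pm\infty$, so ladder times exist. The event $\mathcal L$ that $0$ is a ladder time thus has positive probability. For any $J'$, stationarity gives
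\begin{multline*}
\sum_{t\ge0}Q\Big(\mathcal L,\ \min_{0\le j\le t}S_j\ge-J'\Big)\\
=E_Q\,\#\Big\{t\ge0:\ -t\text{ is a ladder time},\ \min_{-t\le j\le0}S_j\ge S_{-t}-J'\Big\}.
\end{multline*}
For the times counted on the right, the values $S_{-t}$ are distinct and lie within $J'$ of $\min_{j\le0}S_j$. They belong to a fixed lattice because $\beta$ is rational. The sum is therefore finite.

Let $\lambda_0$ be the law of $\zeta_1$ under $Q(\cdot\mid\mathcal L)$. Taking $J'=J+1+|\beta|$ and using the Markov property, we get
\begin{equation}\label{eq:kac}
\sup_R\,R\,q^{\lambda_0}(R)\le\sum_{t\ge0}P^{\lambda_0}\Big(\min_{j\le t}S_j\ge-J\Big)<\infty.
\end{equation}
We record two properties of $\lambda_0$. First, $\lambda_0\le\nu/Q(\mathcal L)$. Second, for every finitary $\tau$ the image $\tau\lambda_0$ is absolutely continuous with respect to $\lambda_0$. This follows from Lemma \ref{lem:quasi}, since $\zeta_1=\theta_{X_1}\sigma_1\zeta_0$ with $\sigma_1$ independent of the past and of $X_1$.

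\emph{The first scale.}
Fix $M=\lceil(2/c_1)^{40}\rceil$, which is legitimate because $c_1$ does not depend on $M$. Let $R_0$ be a large multiple of $M$ and let $\Lambda=\Lambda_{R_0^2}$. Let $\Phi(\eta)$ be the average of $q^{\tau\eta}(R_0)$ over all permutations $\tau$ of $\Lambda$, computed with the clocks outside $\Lambda$ suppressed.

For a uniform $\tau$, the marks read by the walker are sampled without replacement from those of $\eta|_\Lambda$, and at most $2R_0$ are read. So changing one mark of $\eta$ changes $\Phi$ by at most $2R_0/|\Lambda|$. By Lemma \ref{lem:trial}, the mean of $\Phi$ under any $\pi^{F,\xi}$ with $|F|\le r$ is then at least $c_1-o(1)$. The bounded differences inequality gives
\[
\|\{\Phi<c_1/2\}\|\le e^{-c|\Lambda|/R_0^2}\le R_0^{-2r}.
\]
The set $\{\Phi<c_1/2\}$ is open and $\nu$ is tame, so $\lambda_0(\Phi<c_1/2)\le CR_0^{-2}$. For $R_0$ large there is therefore a permutation $\tau$ of $\Lambda$ with $q^{\tau\lambda_0}(R_0)\ge c_1/3$. By absolute continuity we can choose a constant $A$ such that the measure $\lambda=\min(\tau\lambda_0,A\lambda_0)$ satisfies $q^\lambda(R_0)\ge c_1/4$.

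\emph{Iteration.}
Let $R_j=M^jR_0$. For $R\ge R_0$, the set $\tau^{-1}B_R$ is open, depends only on $\Lambda_{R^2}$, and has $\|\tau^{-1}B_R\|\le R^{-2r}$. Hence
\[
\lambda(B_R)\le\frac{\nu(\tau^{-1}B_R)}{Q(\mathcal L)}\le\frac{R^{-2}}{Q(\mathcal L)},
\]
a bound that does not involve $A$. Integrating Proposition \ref{prop:renorm} against $\lambda$ gives, for $R_0$ large,
\[
q^\lambda(R_{j+1})\ge c_1q^\lambda(R_j)-3R_j^{-1/40}\ge c_1q^\lambda(R_j)-3R_0^{-1/40}(c_1/2)^j.
\]
If $3R_0^{-1/40}\le c_1^2/8$, induction yields $q^\lambda(R_j)\ge(c_1/4)(c_1/2)^j$ for all $j$. Since $Mc_1/2>1$, we conclude that $R_jq^\lambda(R_j)\to\infty$. But $\lambda\le A\lambda_0$, so this contradicts \eqref{eq:kac}. Thus $V=v$ a.s., and $X_t/t\to v$ holds $P$-a.s. \qed

\subsection{The bound on the velocity}
Here $d\ge1$, and constants depend only on $d$. Set $X_t=0$ for $t\le0$. Fix $e\in\cN$ and $n\ge1$, let $g=(D-\E_\mu[D])\cdot e$, and define
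\[
m_j(x)=\sum_yp_{2^j}(x,y)\,g(\eta_{n-2^j}(y)),\qquad j\ge0.
\]
The position $X_n$ is chosen before the clocks in $(n-1,n]$ ring, so $E[g(\eta_n(X_n))]=E[m_0(X_n)]$.

Condition on the environment and the walk up to time $n-2^{j+1}$. Then $m_j(x)$ has mean $m_{j+1}(x)$. It is also sub-Gaussian, with variance proxy
\[
C\sum_yp_{2^j}(x,y)^2\le C(\gamma2^j)^{-d/2}.
\]
Indeed, fix a set of particles and let $\xi_y$ indicate that one of them is at $y$ after a given time. Applying \eqref{eq:lig} to this set and to its complement, and expanding products, gives $\E\exp(\sum_yc_y\xi_y)\le\prod_y\E\exp(c_y\xi_y)$ whenever the $c_y$ all have the same sign. Hoeffding's lemma then bounds the right side. The case of $g$ follows from Jensen's inequality and $g=-2+\int_{-2}^2\mathbf 1_{\{g>u\}}\,du$.

Under the same conditioning, $X_n$ takes at most $(2^{j+2}+1)^d$ values. The usual bound on a maximum of sub-Gaussian variables gives
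\[
E\big|m_j(X_n)-m_{j+1}(X_n)\big|\le C\sqrt{j+1}\,(\gamma2^j)^{-d/4}.
\]
Also $E|m_j(X_n)|\le|\Lambda_n|\,E|m_j(0)|\to0$ as $j\to\infty$. Summing over $j$, we get $|E[g(\eta_n(X_n))]|\le C\gamma^{-d/4}$ for every $n\ge1$. By dominated convergence $v=\lim_n\frac1n\sum_{t<n}E[D(\eta_t(X_t))]$, and the proof of Theorem \ref{thm} is complete. \qed

\appendix
\section{}

\subsection{Proof of Lemma \ref{lem:quasi}}
A finitary permutation is a product of transpositions of neighbors, so we may assume that $\tau$ exchanges the endpoints of an edge $b$. Let $A$ be a set with $\P(\sigma_t\in A)=0$. Adding one ring to $b$, at an independent uniform time $s\in(0,t)$, gives clocks whose law is absolutely continuous with respect to $\P$. So a.s., for almost every $s$, the resulting permutation is not in $A$. When $s$ is later than all rings in $(0,t)$ of the edges that touch $b$, this permutation is $\tau\sigma_t$. Such times $s$ a.s.\ have positive measure, so $\P(\tau\sigma_t\in A)=0$. \qed

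\subsection{Proof of Lemma \ref{lem:calm}}
By \eqref{eq:disp}, given the past up to time $s$, the pair $(s,u)$ is fast with probability at most $Ce^{-cu}$. A fast pair with $u\ge K$ can spoil only the $u+1$ times in $[s,s+u]$. By Borel--Cantelli and \eqref{eq:count}, a.s.\ the following holds for all large $n$. There is no fast pair with $s<n$ and $u>(\log n)^2$. For each $u\le(\log n)^2$, there are at most $Ce^{-cu}n+n^{2/3}$ fast pairs $(s,u)$ with $s<n$. The lemma follows with $\eps_K=C\sum_{u\ge K}(u+1)e^{-cu}$. \qed

\end{document}
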